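\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\SF}{\mathcal S}
\newcommand{\RF}{\mathcal R}
\newcommand{\df}{\operatorname{def}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Vt}{\widetilde V}
\newcommand{\sm}{\smallsetminus}

\begin{document}

\title{The planar groups are stable in permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every finitely generated group with a planar Cayley graph is stable in permutations: if permutations of a finite set satisfy its relators at almost every point, then they are close to permutations of the same set that satisfy the relators everywhere. The same holds for all finite extensions of such groups. In particular, surface groups are stable, which settles the question left open by the flexible stability theorem of Lazarovich, Levit and Minsky.
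\end{abstract}

\section{Introduction}

A group is \emph{planar} if it has a planar Cayley graph. Georgakopoulos and Hamann \cite{GH} proved that the finitely generated planar groups are those defined by a finite presentation of a particular shape, which an algorithm can recognise. Thus a planar Cayley graph is forced by a finite list of walks that have to close up at every vertex. Related local-to-global questions are studied in \cite{Geo}. In this paper we ask what can be said about a finite graph in which these walks close up at \emph{most} vertices.

Let $\langle\SF\mid\RF\rangle$ be a finite presentation of a group $\Gamma$, and assign to each generator a permutation of a set of $N$ points. The group $\Gamma$ is \emph{stable} (in permutations) if for every $\eta>0$ there is an $\varepsilon>0$, independent of $N$, with the following property. Whenever every relator moves at most $\varepsilon N$ points, we can change each permutation at no more than $\eta N$ points so as to obtain an action of~$\Gamma$. Call a group \emph{virtually planar} if it has a planar subgroup of finite index. Our main result is:

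\begin{thm}\label{main}
Every finitely generated virtually planar group is stable.
\end{thm}

The essential case is already of interest.

\begin{cor}\label{surf}
The fundamental group of every closed surface is stable. So is every finitely generated discrete group of isometries of the hyperbolic plane.
\end{cor}

Stability was introduced by Glebsky and Rivera \cite{GR}, who proved it for finite groups. Arzhantseva and P\u aunescu \cite{AP} proved it for abelian groups, Becker, Lubotzky and Thom \cite{BLT} for virtually polycyclic groups, and Lazarovich and Levit \cite{LL} for virtually free groups. On the other hand, Becker and Lubotzky \cite{BL} showed that an infinite residually finite group with property (T) is never stable, the reason being that one cannot repair an action after deleting a point from it. This led to the weaker notion of \emph{flexible} stability, where $\eta N$ new points may be added.

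The closest earlier result is the theorem of Lazarovich, Levit and Minsky \cite{LLM} that the fundamental group of a closed orientable surface of genus at least 2 is flexibly stable. Whether the new points are needed was left open, and we are not aware of a later solution. For the other cocompact groups covered by Corollary~\ref{surf}, for example the hyperbolic triangle groups, even flexible stability appears to be new.

\subsection{Removing sheets from a cover}

We sketch the proof for a surface group. An action is a finite cover of the surface, and an approximate action is a cover with few branch points. The method of \cite{LLM} gets rid of $\varepsilon N$ branch points at the price of about $\varepsilon\log(1/\varepsilon)N$ new sheets. To pay this price we have to take sheets away from an unbranched cover, which may well be an expander. If we delete a proportion $\delta$ of the vertices at random and reconnect the loose edges, then we create about $\delta N$ branch points. Repairing them costs more than we have gained.

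The main idea is to reconnect a loose edge only to a \emph{twin}, an edge whose surroundings look the same up to a large distance. We first fix a rooted spanning forest in the dual graph, and make it part of what twins have to agree on. After the reconnection, the edges crossing the forest can be redrawn so that every face other than a root closes up. Where the cover grows quickly, a shallow forest has very few roots. Where it grows slowly, we delete whole clusters with small boundary instead of single vertices. In this way the number of branch points drops to a small multiple of $\delta N/\log(1/\delta)$, and the repair becomes affordable.

Dual forests are used by Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT} to prove that planar groups are treeable, and gluing edges according to their local types goes back at least to Bowen \cite{Bow}.

\medskip
After the definitions in Section~\ref{secDef}, we reduce Theorem~\ref{main} in Section~\ref{secGog} to two properties of virtual surface groups. Section~\ref{secFlex} establishes the first, flexible stability, and Section~\ref{secShr} the second, which we call shrinkability. The proof is assembled in Section~\ref{secConc}, and Section~\ref{secFR} contains some open problems.

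\section{Definitions}\label{secDef}

Constants implied by $O(\cdot)$ depend only on the group and on choices fixed along with it, such as a presentation. In particular they never depend on the parameters $\theta,\delta,h$ below. The notation $o(|X|)$ refers to $|X|\to\infty$ with all parameters fixed.

\subsection{Approximate actions}

Let $\Gamma=\langle\SF\mid\RF\rangle$ be a finite presentation. An \emph{$\SF$-graph} is a finite set $X$ together with a permutation of $X$ for each $s\in\SF$. We view it as a directed graph with edges coloured by $\SF$. Its \emph{defect} $\df X$ is the number of pairs $(x,R)\in X\times\RF$ with $Rx\ne x$. If $\df X=0$, then $X$ is a \emph{$\Gamma$-set}. We write $X^F$ for the set of points fixed by a subgroup $F$. A subset $U$ of an $\SF$-graph is made into an $\SF$-graph by extending the induced partial permutations of $U$ arbitrarily.

The \emph{distance} $d(X,Y)$ of two $\SF$-graphs is the least $k$ such that they become isomorphic after deleting at most $k$ vertices from each. It satisfies the triangle inequality, and $\bigl||X|-|Y|\bigr|\le d(X,Y)$. The defects of $X$ and $Y$ differ by $O(d(X,Y))$, and so do the numbers of points fixed by any given finite set of words.

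\begin{defi}
The group $\Gamma$ is \emph{flexibly stable} if for every $\eta>0$ there is an $\varepsilon>0$ such that every $\SF$-graph $X$ with $\df X\le\varepsilon|X|$ satisfies $d(X,Y)\le\eta|X|$ for some $\Gamma$-set $Y$. It is \emph{stable} if, moreover, $Y$ can be chosen with $|Y|=|X|$.
\end{defi}

This agrees with the definition in the introduction, because if $|X|=|Y|$ then some bijection $X\to Y$ commutes with each generator at all but $2d(X,Y)$ points. Rewriting one finite generating set in terms of another shows that neither notion depends on the presentation; see \cite{AP}.

The next definition says that a small, representative part of any large action can be discarded. We only apply it to groups with finitely many conjugacy classes of finite subgroups.

\begin{defi}\label{defshr}
A group $V$ is \emph{shrinkable} if for every $\theta>0$ and every sufficiently small $\delta>0$ the following holds. For every sufficiently large finite $V$-set $X$ there is a $V$-set $Y$ with $d(X,Y)\le\theta|X|$ and
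\[
\bigl||Y^F|-(1-\delta)|X^F|\bigr|\le\theta\delta|X|\qquad\text{for every finite subgroup $F\le V$.}
\]
\end{defi}

Taking $F=1$ shows that $|Y|$ is close to $(1-\delta)|X|$.

\subsection{Planar groups}

By a \emph{virtual surface group} we mean a group that acts properly and cocompactly by isometries on the hyperbolic plane $\HH$. The action may have a finite kernel, and it may reverse orientation. By Kerckhoff's theorem \cite{Ker}, these are exactly the groups containing the fundamental group of a closed hyperbolic surface with finite index. They are residually finite. By Scott's theorem \cite{Sco}, each of their finitely generated subgroups is an intersection of subgroups of finite index.

\begin{thm}\label{struct}
A finitely generated virtually planar group is the fundamental group of a finite graph of groups with finite edge groups, in which every vertex group is finite, virtually $\Z^2$, or a virtual surface group.
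\end{thm}

This is well known. Such a group has a subgroup of finite index that is a free product of finitely many free groups and fundamental groups of closed surfaces; see \cite{Dro,Mac}. It is therefore finitely presented, and Dunwoody's theorem \cite{Dun} splits it over finite groups into finite and one-ended groups. By the Kurosh subgroup theorem, each of the one-ended groups has a subgroup of finite index that is the fundamental group of a closed surface.

\subsection{Clusters}

We will use the following standard decomposition twice.

\begin{lem}\label{cluster}
Let $D$ be a graph with $m$ vertices and maximum degree at most $n$. Let $0<h<1$, $K\ge2$ and $\rho=\lceil 2nh^{-1}\log K\rceil$. Then the vertices of $D$ can be partitioned into \emph{clusters} of size at most $K$ and a remainder $W$, so that at most $hm$ edges join different parts, and every ball of radius $\rho$ in the induced subgraph $D[W]$ has at least $K$ vertices.
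\end{lem}
\begin{proof}
Start with all vertices in $W$. As long as some non-empty $A\subseteq W$ with $|A|\le K$ sends at most $h|A|$ edges to $W\sm A$, remove $A$ from $W$ and make it a cluster. At the end, every ball in $D[W]$ with at most $K$ vertices grows by a factor of at least $1+h/n$ when its radius is increased by 1. Finally, $(1+h/n)^\rho\ge K$.
\end{proof}

\section{Graphs of groups}\label{secGog}

In this section $\Gamma$ is the fundamental group of a finite graph of groups with finite edge groups $E_e$ and finitely presented, residually finite vertex groups $V_i$. We use the usual presentation \cite{Ser}. It consists of presentations of the $V_i$, a letter $t_e$ for each edge that conjugates one copy of $E_e$ to the other, and the relators $t_e$ for the edges of a spanning tree.

A \emph{system} consists of finite $V_i$-sets $X_i$ and, for each edge $e=ij$, an $E_e$-equivariant bijection $t_e\colon X_i\to X_j$. Identifying the $X_i$ along the spanning tree turns a system into a $\Gamma$-set, and every $\Gamma$-set arises in this way. Arguments similar to the next two lemmas appear in \cite{LL,GS}.

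\begin{lem}\label{balance}
Let $X_i$ be finite $V_i$-sets. For each edge $e=ij$, let $t_e$ be an equivariant bijection between $E_e$-invariant subsets of $X_i$ and $X_j$, each of which misses at most $k$ points. Then we can add $O(k)$ points to the $X_i$ and extend the $t_e$ so as to obtain a system.
\end{lem}
\begin{proof}
For a family $X=(X_i)$ of $V_i$-sets, let $\partial X$ be the integer vector that lists, for each edge $e=ij$ and each isomorphism type of $E_e$-orbit, the number of such orbits in $X_i$ minus their number in $X_j$. These vectors generate a subgroup of a finitely generated free abelian group. Fix generators $\partial W_1,\dots,\partial W_p$ for it, where each family $W_l$ consists of one transitive set at one vertex and is empty elsewhere. Our family has $\|\partial X\|=O(k)$. Hence $\partial X=\sum c_l\,\partial W_l$ with integers $c_l$ of size $O(k)$.

We claim that there is a finite $\Gamma$-set $P$ whose restrictions to the vertex groups contain disjoint copies of all the $W_l$. Choose normal subgroups $N_i\le V_i$ of finite index that meet the edge groups trivially and act trivially on the $W_l$. Then $\Gamma$ maps onto the fundamental group of a graph of the finite groups $V_i/N_i$. That group is virtually free, so it has a finite quotient $Q$ in which all the $V_i/N_i$ embed. If $W_l=V_i/H$, then $W_l$ is a $V_i$-orbit in $Q/(H/N_i)$. Let $P$ be the disjoint union of these coset spaces.

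Now take $\max|c_l|$ copies of $P$, viewed as a family. For each $l$ remove $c_l$ copies of $W_l$, or add $-c_l$ copies if $c_l<0$. As $\partial P=0$, the resulting family $Z$ has $\partial Z=-\partial X$. So for each edge $e=ij$ the unmatched parts of $X_i\sqcup Z_i$ and $X_j\sqcup Z_j$ are isomorphic $E_e$-sets, and $t_e$ extends.
\end{proof}

\begin{lem}\label{gogflex}
If all the $V_i$ are flexibly stable, then so is $\Gamma$. If all the $V_i$ are finite, then every $\SF$-graph $X$ is at distance $O(\df X)$ from a $\Gamma$-set.
\end{lem}
\begin{proof}
Suppose that $\df X\le k$, and that for each $i$ the restriction of $X$ to the generators of $V_i$ is within distance $k$ of a $V_i$-set $X_i$. The permutation $t_e$ of $X$ induces a partial bijection $X_i\to X_j$ that is defined, and commutes with $E_e$, at all but $O(k)$ points. Restrict it to the $E_e$-orbits containing no exceptional point, and apply Lemma~\ref{balance}. We obtain a $\Gamma$-set at distance $O(k)$ from $X$, which proves the first statement.

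For the second, present each $V_i$ by its multiplication table. The points at which all relators of $V_i$ hold then form a $V_i$-set, so we can take $k=O(\df X)$.
\end{proof}

\begin{lem}\label{gogstable}
If all the $V_i$ are flexibly stable and shrinkable, then $\Gamma$ is stable.
\end{lem}
\begin{proof}
Let $\theta>0$ be small, and let $\delta<\theta$ be small enough for Definition~\ref{defshr} to apply to all the $V_i$. Let $X$ be a large $\Gamma$-set, and shrink its restriction to each $V_i$ to a $V_i$-set $Y_i$.

Consider an edge $e=ij$. As in the previous proof, $t_e$ induces an equivariant bijection between subsets of $Y_i$ and $Y_j$ that miss $O(\theta|X|)$ points. The number of $E_e$-orbits of a given type is a linear function of the numbers of fixed points of the subgroups of $E_e$. So for each type, the numbers of orbits in $Y_i$ and $Y_j$ differ by $O(\theta\delta|X|)$. We can therefore extend our bijection equivariantly until it misses only $O(\theta\delta|X|)$ points. For small $\theta$, Lemma~\ref{balance} now yields a $\Gamma$-set $Y$ with
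\begin{equation}\label{shrunk}
d(X,Y)=O(\theta|X|)\quad\text{and}\quad |Y|\le(1-\delta+O(\theta\delta))|X|\le(1-\delta/2)|X|.
\end{equation}

Now let $X_0$ be an $\SF$-graph with $\df X_0\le\varepsilon|X_0|$. We may assume that $|X_0|\ge1/\varepsilon$, as otherwise its defect is zero. If $\varepsilon$ is small enough, then Lemma~\ref{gogflex} gives a large $\Gamma$-set $X$ with $d(X_0,X)\le\delta|X_0|/2$. The $\Gamma$-set $Y$ from \eqref{shrunk} then has $|Y|\le|X_0|$ and $d(X_0,Y)=O(\theta|X_0|)$. Add $|X_0|-|Y|$ fixed points to $Y$; this at most doubles the distance.
\end{proof}

The amenable vertex groups are easy to deal with.

\begin{lem}\label{amen}
A group $V$ that is finite or virtually $\Z^2$ is stable and shrinkable.
\end{lem}
\begin{proof}
All virtually polycyclic groups are stable \cite{BLT}. Let $\delta<\theta/2$, let $h$ be very small, and apply Lemma~\ref{cluster} to the graph of a $V$-set $X$. Balls of radius $\rho$ have $O(\rho^2)$ vertices, so $W$ is empty if $K$ is large in terms of $h$. Delete each cluster independently with probability $\delta$, and let $U$ be what is left. By Chebyshev's inequality there is an outcome with $|U\cap X^F|=(1-\delta)|X^F|+o(|X|)$ for all finite $F\le V$. Only $O(h|X|)$ edges leave $U$, so $\df U=O(h|X|)$. By stability, $d(U,Y)/|X|$ is as small as we wish for some $V$-set $Y$, provided that $h$ is small enough. This $Y$ is as required.
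\end{proof}

\section{Proof of flexible stability of virtual surface groups}\label{secFlex}

In this section and the next, $V$ is a virtual surface group. We prove the following for the presentation of $V$ fixed below.

\begin{thm}\label{flex}
Every $\SF$-graph $X$ with $\df X\le k$, where $k\ge1$, is at distance $O\bigl(k\log(2+|X|/k)\bigr)$ from a $V$-set. In particular, $V$ is flexibly stable.
\end{thm}

We follow the plan of \cite{LLM}: cut a branched cover along a short graph, and then cap off the pieces. The cutting argument is essentially theirs. To allow for torsion, reflections and a finite kernel we carry out both steps equivariantly, and for the second step we give a different argument.

\subsection{Actions as branched covers}\label{secCov}

Tile $\HH$ by the Dirichlet domains of the orbit of a point whose stabiliser is the kernel of the action. We call the points of this orbit the \emph{centres} of the tiles. Subdivide every edge at its midpoint, so that no element of $V$ inverts an edge. Let $n$ be the number of edges of a tile.

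Fix a torsion-free, orientation-preserving normal subgroup $V_0\le V$ of finite index. Then $M:=V_0\backslash\HH$ is a closed oriented hyperbolic surface with a cell structure, and $\Phi:=V/V_0$ acts on it. Write $M^1$ for its 1-skeleton. An element of $\Phi$ that stabilises a face of $M$ acts trivially on $M$.

Let $T$ be the universal cover of the 1-skeleton of the tiling. Let $\Vt$ be the group of pairs consisting of an element of $V$ and a lift of its action to $T$. It acts on the tree $T$ cocompactly, and its vertex stabilisers map isomorphically onto those of $V$. So $\Vt$ is the fundamental group of a finite graph of finite groups, and we present it as in Section~\ref{secGog}, with generating set $\SF$. Adding one relator, the boundary of a tile, gives our presentation of $V$.

A \emph{$\Phi$-cover} is a finite covering graph of $M^1$ with an action of $\Phi$ that lifts the action on $M^1$. If $\Vt_0$ is the preimage of $V_0$ in $\Vt$, then a finite $\Vt$-set $X$ gives the $\Phi$-cover
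\[
G(X):=\Vt_0\backslash(T\times X).
\]
Conversely, every $\Phi$-cover is of this form. We recover $X$ as the fibre over a base vertex, on which each generator acts by lifting a fixed walk and then applying a fixed element of $\Phi$. Consequently,
\begin{equation}\label{dict}
\begin{minipage}{0.85\textwidth}
if $G(X)$ and $G(Y)$ become equivariantly isomorphic over $M^1$ after deleting at most $k$ vertices and edges from each, then $d(X,Y)=O(k)$.
\end{minipage}
\end{equation}

The boundary of a face of $M$ lifts to closed walks in $G(X)$, each of which covers it with some degree $j\ge1$. To each of them we attach the $j$-fold cover of the face, branched at the centre. This gives a closed surface $\Sigma(X)$ with an action of $\Phi$ and an equivariant map to $M$. We pull back the metric of $M$. Then $\Sigma(X)$ is hyperbolic except at the \emph{branch points}, where the angle is $2\pi j$ with $j\ge2$, and its area is $O(|X|)$. Let $b(X)$ be the sum of these degrees $j\ge2$. It is a constant multiple of $\df X$, so $X$ is a $V$-set if and only if $b(X)=0$.

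A \emph{piece} is a compact hyperbolic surface $R$ with geodesic boundary, together with an action of $\Phi$ and an equivariant local isometry $R\to M$. It need not be connected. We write $|\partial R|$ for the length of its boundary. A piece without boundary covers $M$, and so it is $\Sigma(Y)$ for a $V$-set $Y$.

\subsection{Cutting}

\begin{lem}\label{cut}
Let $X$ be a $\Vt$-set with $b=b(X)>0$. Then $\Sigma=\Sigma(X)$ contains a $\Phi$-invariant piece $R$, avoiding the branch points, such that $|\partial R|$ and $\area(\Sigma\sm R)$ are $O\bigl(b\log(2+|X|/b)\bigr)$.
\end{lem}
\begin{proof}
Let $P$ be the set of branch points. For $p\in P$ and a direction $\xi$ at $p$, follow the geodesic in direction $\xi$ for as long as it is a shortest path to $P$. Let $t(\xi)$ be the length obtained, and let $q$ be the endpoint.

The exponential map at $q$ immerses an open hyperbolic disc of radius $t(\xi)$ in $\Sigma\sm P$, and it sends a point $\tilde p$ of the boundary circle to $p$. A second point of that circle is sent to $P$. Indeed, otherwise we could immerse a slightly larger disc tangent at $\tilde p$, contradicting the maximality of $t(\xi)$. The chord between these two points gives a geodesic segment $c(\xi)$ from $p$ to $P$ of length at most $2t(\xi)$.

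The length of $c(\xi)$ is at least the minimal distance $s$ between centres of tiles in $\HH$. Hence the angle $\alpha$ between $c(\xi)$ and $\xi$ satisfies
\[
\cos\alpha\ge\frac{\tanh(s/2)}{\tanh t(\xi)}\ge\tanh(s/2).
\]
So $\alpha\le\alpha_0$ for a constant $\alpha_0<\pi/2$. Fix $\beta>0$ with $2\pi/\beta\in\Z$ and $2\alpha_0+2\beta<\pi$.

Divide the directions at the branch points into $N=2\pi b/\beta$ intervals of length $\beta$, and let $t_i$ be the infimum of $t$ on the $i$th interval. The corresponding open sectors of radius $t_i$ are embedded and pairwise disjoint, since each of their points has a unique shortest path to $P$. Thus $\sum\beta(\cosh t_i-1)\le\area\Sigma$. By Jensen's inequality, $\sum t_i=O\bigl(b\log(2+|X|/b)\bigr)$.

In the $i$th interval choose $\xi_i$ with $t(\xi_i)\le t_i+1$, and let $C$ be the union of the segments $c(\xi_i)$ and all their $\Phi$-translates. Its length is $\ell=O\bigl(b\log(2+|X|/b)\bigr)$. At every branch point, the angles between consecutive segments of $C$ are at most $2\alpha_0+2\beta<\pi$. Segments may cross, but the angles at a crossing are less than $\pi$ too.

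Cut $\Sigma$ along $C$. Each resulting component $Q$ with non-empty boundary is a hyperbolic surface with locally convex boundary, and every boundary curve has a corner. So its universal cover is a convex subset of $\HH$. If $Q$ is a disc, then its area is at most its perimeter. Otherwise its convex core lies in its interior. The core is a closed geodesic if $Q$ is an annulus, and a surface with geodesic boundary in the remaining cases.

The rest of $Q$ consists of collars. In Fermi coordinates about its inner boundary, a collar has the form $\{0\le r\le f(u)\}$. Its area is $\int\sinh f\,du$, and its outer boundary has length at least $\int\cosh f\,du$. So both the area and the inner boundary length are at most the outer boundary length.

Let $R$ be the union of the two-dimensional cores and the components of $\Sigma$ that have no branch point. Then $R$ is $\Phi$-invariant, $|\partial R|\le2\ell$ and $\area(\Sigma\sm R)\le2\ell$.
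\end{proof}

\subsection{Capping}

We first make all boundary curves short by attaching pairs of pants. Similar uses of the geodesic flow can be found in \cite{KM}.

\begin{lem}\label{short}
There is a constant $\lambda$ such that every piece $R$ is contained in a piece $R^+$ whose boundary curves are all shorter than $\lambda$, where the number of these curves and $\area(R^+\sm R)$ are $O(|\partial R|)$.
\end{lem}
\begin{proof}
Fix $L_0$ so large that every two-way infinite broken geodesic in $\HH$ with sides of length at least $L_0$ and angles at least $\pi/3$ is an embedded quasi-geodesic. The geodesic flow of $M$ is mixing \cite{Hed}. By compactness, there is therefore an $L_1\ge L_0$ with the following property. Given two unit tangent vectors of $M$, some geodesic arc with length in $[L_0,L_1]$ joins their base points, with initial and final directions within $\pi/6$ of the given vectors. Put $L=L_1+1$ and $\lambda=3L|\Phi|$.

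Let $\gamma$ be a boundary curve of length at least $\lambda$. Its stabiliser acts on it as a cyclic or dihedral group, so it has a fundamental arc of length at least $3L$. We can therefore choose an arc $I\subset\gamma$ of length $L$ whose distinct translates are at least $2L$ apart along $\partial R$, and whose stabiliser fixes it pointwise. That stabiliser fixes the component of $R$ containing $I$, and so it acts trivially on $M$.

Let $p,q$ be the ends of $I$. Attach to $R$ an abstract arc $a$ from $p$ to $q$. Map it to a geodesic of $M$ with length in $[L_0,L_1]$ that leaves $p$ within $\pi/6$ of the outward normal and reaches $q$ within $\pi/6$ of the inward normal. Attach the translates of $a$ to the translates of $I$, one to each.

As $M$ is oriented, the same side of $a$ faces $I$ at both ends. So if $\gamma$ contains $j$ translates of $I$, then it is replaced by $j+1$ closed broken geodesics. Of these, $j$ have length at most $L+L_1<\lambda$, and the remaining one has length at most $|\gamma|-j(L-L_1)=|\gamma|-j$.

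Each of these curves has sides of length at least $L_0$, and its angles on the side facing away from $R$ lie in $[\pi/3,2\pi/3]$. It therefore develops to a quasi-geodesic that bounds a convex region on that side. This region contains the geodesic with the same ideal endpoints. The strip between the two lines, divided by the holonomy of the curve, is an annulus immersed in $M$. One of its boundary curves is the broken geodesic, and the other is a shorter closed geodesic.

Glue in all these annuli. The angles at $p$ and $q$ add up to $2\pi$, and the construction is equivariant, so we obtain a piece. By the Gauss--Bonnet formula its area has grown by $2\pi$ for each attached arc, and it has gained one boundary curve for each arc. The total length of the boundary curves of length at least $\lambda$ has dropped by at least the number of arcs. Repeating this step, we finish after attaching at most $|\partial R|$ arcs. Finally, $R$ itself has $O(|\partial R|)$ boundary curves, as none is shorter than the systole of $M$.
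\end{proof}

The next lemma is the geometric form of Scott's theorem. It gives no bound on the area.

\begin{lem}\label{scott}
Every piece embeds, equivariantly and over $M$, in a piece without boundary.
\end{lem}
\begin{proof}
We may assume that the piece is the orbit of one component $R_1$. Identify the universal cover of $R_1$ with a convex set $C\subseteq\HH$. Let $H$ consist of those $g\in V$ whose image in $\Phi$ stabilises $R_1$ and whose action on $\HH$ restricts on $C$ to a lift of the action of that image on $R_1$. Then $H$ is finitely generated and acts cocompactly on $C$, and our piece is $V_0\backslash(V\times_HC)$.

The elements $g\in V$ with $gC\cap C\ne\emptyset$ form finitely many double cosets of $H$. By Scott's theorem, some subgroup $H'\supseteq H$ of finite index avoids all of these except $H$ itself. Then $(g,c)\mapsto(gH',gc)$ induces an embedding of our piece in $V_0\backslash(V/H'\times\HH)=\Sigma(V/H')$.
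\end{proof}

\begin{lem}\label{cap}
The interior of every piece $R$ embeds, equivariantly and over $M$, in a piece without boundary of area $\area R+O(|\partial R|)$.
\end{lem}
\begin{proof}
The \emph{type} of a $\Phi$-orbit of boundary curves is its isomorphism class as a union of circles with an action of $\Phi$, a map to $M$ and an inward normal direction. Reversing the normal direction of a type $\tau$ gives the opposite type $\bar\tau$. Two distinct orbits of opposite types can be glued together, and the result is again a piece.

There are only finitely many types of curves shorter than $\lambda$. Let $A$ be the abelian group generated by these types, subject to the relations $\tau+\bar\tau=0$. A piece $Z$ whose boundary curves are shorter than $\lambda$ has a class $[\partial Z]\in A$. If this class is zero, then the orbits of boundary curves of $Z$ can be glued together in pairs.

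The classes $[\partial Z]$ form a subgroup $B$ of $A$. Indeed, sums come from disjoint unions, and $-[\partial Z]$ is the class of the complement of the interior of $Z$ in the closed piece provided by Lemma~\ref{scott}. Fix finitely many pieces whose classes form a symmetric generating set of $B$.

Subgroups of finitely generated abelian groups are undistorted. So for the piece $R^+$ of Lemma~\ref{short}, the class $-[\partial R^+]$ is a sum of $O(|\partial R|)$ of these generators. Take the disjoint union of $R^+$ with the corresponding pieces, and glue its boundary orbits together in pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flex}]
By Lemma~\ref{gogflex}, applied to $\Vt$, we may assume that $X$ is a $\Vt$-set with $0<b(X)=O(k)$. Put $\ell=k\log(2+|X|/k)$. Lemmas~\ref{cut} and~\ref{cap} give a piece $R$ and a $V$-set $Y$ such that the interior of $R$ lies in both $\Sigma(X)$ and $\Sigma(Y)$. In each of them its complement has area $O(\ell)$, and $|\partial R|=O(\ell)$.

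In either surface, a face that is not contained in the interior of $R$ is branched, or meets $\partial R$, or lies in the complement of $R$. So the degrees of these faces add up to $O(\ell)$. By \eqref{dict}, we have $d(X,Y)=O(\ell)$.
\end{proof}

\section{Every virtual surface group is shrinkable}\label{secShr}

We keep the notation of Section~\ref{secCov}. Let $X$ be a finite $V$-set, let $G=G(X)$, and let $\Sigma=\Sigma(X)$, which has no branch points. Fix a $\Phi$-invariant orientation of the edges of $M^1$ and lift it to $G$, so that every edge has a tail and a head.

\subsection{Forests and detours}

Let $D$ be the graph whose vertices are the $\Phi$-orbits of faces of $\Sigma$, and whose edges are the orbits of those edges of $G$ that separate faces from different orbits. It has maximum degree at most $n$, and its number of vertices is $O(|X|)$.

Fix a rooted spanning forest of $D$ of depth at most $\rho'\ge1$. The stabiliser of a face of $\Sigma$ fixes that face pointwise. Hence each edge of $D$ at the orbit of a face $f$ is represented by exactly one edge on the boundary of $f$. So our forest lifts to a $\Phi$-invariant rooted spanning forest of the dual graph of $G$, of the same depth. We call an edge of $G$ a \emph{forest edge} if it is dual to an edge of this forest, and \emph{free} otherwise.

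Let $e$ be a forest edge, traversed in either direction, and let $f$ be the face at $e$ that is farther from the root. The \emph{detour} of $e$ is the walk with the same ends as $e$ that runs along the rest of the boundary of $f$, where every forest edge met is replaced by its own detour. This recursion moves away from the root, so it terminates. A detour consists of free edges, its length is at most $n^{\rho'}$, and reversing $e$ reverses its detour.

The \emph{expansion} of a walk is obtained by replacing its forest edges by their detours. By construction,
\begin{equation}\label{trivial}
\begin{minipage}{0.85\textwidth}
the expansion of the boundary walk of any face that is not a root reduces to the trivial walk by cancelling backtracks.
\end{minipage}
\end{equation}

\subsection{Switching twins}

The \emph{mark} of a vertex $x$ of $G$ records its image in $M^1$, which of the directed edges at that image lift to forest edges at $x$, and the projections to $M^1$ of the detours of these forest edges. The \emph{$j$-profile} of $x$ records, for every walk of length at most $j$ in $M^1$ starting at the image of $x$, the mark at the end of its lift at $x$. Marks and profiles always refer to the original graph~$G$.

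Put $r=n^{\rho'+1}$. Two free edges are \emph{twins} if they have the same image in $M^1$ and the same stabiliser in $\Phi$, their tails have the same $r$-profile, and their heads have the same $r$-profile. Two orbits of free edges are twins if they contain twin edges. This is an equivalence relation, and the number of its classes is bounded in terms of $\rho'$.

To \emph{switch} two distinct twin orbits, we pick twins $e,e'$ in them and exchange the heads of $ge$ and $ge'$ for all $g\in\Phi$. This is well defined since $e$ and $e'$ have the same stabiliser.

\begin{lem}\label{switch}
Switch any collection of disjoint pairs of twin orbits, and let $k$ be the number of edges involved. Then the forest edges can be redrawn so that we obtain a $\Phi$-cover $G(X')$, on the same vertices as $G$, with the following properties.
\begin{enumerate}[\rm(i)]
\item The ends of each new forest edge are joined by a walk of at most $r$ new free edges.
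\item $d(X,X')=O(\rho'k)$.
\item $\df X'=O(k')$, where $k'$ is the number of trees of the forest that contain a face incident with a switched edge.
\end{enumerate}
\end{lem}
\begin{proof}
We first prove the following by induction on $j\le r$.
\begin{equation}\label{same}
\begin{minipage}{0.85\textwidth}
Suppose that a walk of length $j$ in $M^1$ lifts at $x$ to a walk of free edges of $G$ ending at $y$. Then it also lifts at $x$ to a walk of new free edges, and this ends at a vertex $y'$ with the same $(r-j)$-profile as $y$.
\end{minipage}
\end{equation}
Suppose that this holds for some $j<r$, and extend the walk by an edge whose lift at $y$ is free. As $y$ and $y'$ have the same mark, its lift at $y'$ is free too. In $G$, these two lifts end at vertices with the same $(r-j-1)$-profile. Switching replaces the far end of the lift at $y'$ by a vertex with the same $r$-profile, if it changes it at all. This proves \eqref{same}.

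Now let $e$ be a forest edge of $G$ from $x$ to $y$, and let $w$ be the projection of its detour. By \eqref{same}, $w$ lifts at $x$ to a walk of new free edges, which ends at a vertex $y'$ with the same mark as $y$. We redraw $e$ as an edge from $x$ to $y'$ with the same image in $M^1$. According to the mark of $y'$, the reverse of that image lifts to a forest edge at $y'$ whose detour projects to $w^{-1}$. Our rule therefore redraws this edge so that it leads back to $x$. So the rule is consistent, and every directed edge of $M^1$ still has exactly one lift at each vertex above its start. The rule commutes with $\Phi$. Thus we have a $\Phi$-cover $G(X')$ satisfying (i).

A forest edge is unchanged unless its detour contains a switched edge. A free edge can only lie in the detours of the forest edges between one of its two faces and the root of that face. There are at most $2\rho'$ of those, so (ii) follows from \eqref{dict}.

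For (iii), consider a walk once around a face of $M$, and its lift to $G$ at a vertex $x$. This lift bounds a face $f$ of $\Sigma$, and its expansion has length at most $r$. Applying \eqref{same} after each side of $f$, we see that the lift at $x$ to $G(X')$ passes through vertices with the same marks as the old lift. Hence it ends where the lift of the same projected expansion ends. If $f$ is not a root, then that expansion is trivial by \eqref{trivial}, so the new lift is closed. If $f$ is a root and no face of its tree is incident with a switched edge, then the new lift is the old one. So only $O(k')$ of these lifts fail to close up.
\end{proof}

\subsection{Choosing the part to be discarded}

\begin{thm}\label{shrink}
Every virtual surface group is shrinkable.
\end{thm}
\begin{proof}
Given $\theta>0$, let $c$ be a small constant multiple of $\theta$, and let $\delta$ be small in terms of $c$. Put
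\[
h=\frac{c}{\log(1/\delta)},\qquad K=\lceil\delta^{-2}\rceil .
\]
Apply Lemma~\ref{cluster} to $D$. This gives clusters, a remainder $W$, and a radius $\rho=O(c^{-1}\log^2(1/\delta))$.

Choose as roots a maximal set of vertices of $W$ at pairwise distance more than $2\rho$ in $D[W]$. The balls of radius $\rho$ around them are disjoint, so there are $O(\delta^2|X|)$ roots. Extend them to a spanning forest of $D[W]$ of depth at most $\rho'=2\rho$. Let every vertex in a cluster form a tree by itself. We use this forest for the construction above.

\medskip
We group the orbits of vertices of $G$ into \emph{blocks}. For each cluster, the vertices all of whose incident faces belong to that cluster form one block. Every other orbit of vertices is a block by itself. Call a vertex \emph{mixed} if its incident faces do not all belong to the same part of the partition of $D$. A mixed vertex is an end of an edge separating faces from different parts, so there are $O(h|X|)$ mixed vertices.

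Colour each block red with probability $\delta$, independently. Call an edge \emph{bichromatic} if exactly one of its ends is red. For any edge, the event that only its tail is red and the event that only its head is red have the same probability, which is at most $\delta$. The sizes of the blocks and the number of twin classes are bounded independently of $X$. So by Chebyshev's inequality, if $X$ is large then some colouring has all of the following properties.
\begin{enumerate}[(a)]
\item There are $O(\delta|X|)$ bichromatic edges, and $O(\delta h|X|)$ of them have a mixed end.
\item In each twin class, the number of orbits of edges with only the tail red and the number with only the head red differ by $o(|X|)$.
\item For each vertex $u$ of $M^1$ and each subgroup of its stabiliser in $\Phi$, the number of red vertices above $u$ fixed by that subgroup is $\delta$ times the number of all such fixed vertices, up to $o(|X|)$.
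\end{enumerate}

In each twin class, pair off as many orbits as possible of the two kinds in (b), and switch these pairs. None of the edges produced by a switch is bichromatic. Let $X'$ be the $\Vt$-set given by Lemma~\ref{switch}. By (b), only $o(|X|)$ free edges of $G(X')$ are bichromatic. By Lemma~\ref{switch}(i), the same is then true of all its edges. By (a) and Lemma~\ref{switch}(ii),
\begin{equation}\label{near}
d(X,X')=O(\rho\delta|X|).
\end{equation}

Next we count the trees in Lemma~\ref{switch}(iii). There are $O(\delta^2|X|)$ trees above $W$. Any other tree is a single face belonging to a cluster. If such a face has a switched edge, then the ends of that edge lie in different blocks, and so one of them is mixed. By (a), we obtain
\begin{equation}\label{few}
\df X'=O\bigl((\delta h+\delta^2)|X|\bigr).
\end{equation}

\medskip
Let $U\subseteq X'$ be the set of vertices in the base fibre that are not red. The colouring is $\Phi$-invariant and $G(X')$ has $o(|X|)$ bichromatic edges. So each generator maps all but $o(|X|)$ points of $U$ into $U$. Hence the bound \eqref{few} holds for $\df U$ as well, and $d(X',U)=O(\delta|X|)$ by (c). Theorem~\ref{flex} now provides a $V$-set $Y$ with
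\begin{equation}\label{cheap}
d(U,Y)=O\bigl((\delta h+\delta^2)\log(1/\delta)\,|X|\bigr)=O(c\delta|X|).
\end{equation}
Together with \eqref{near} this gives $d(X,Y)\le\theta|X|$, since $\rho\delta\to0$ as $\delta\to0$.

It remains to count fixed points. Let $F\le V$ be finite. It fixes a point of $\HH$, and hence a vertex of the tiling, because tile stabilisers act trivially and no edge is inverted. Let $u$ be the image of this vertex in $M^1$, and lift $F$ to a vertex stabiliser in $\Vt$. Lifting a fixed walk from the base vertex to $u$ identifies the $F$-set $X'$ with the fibre of $G(X')$ over $u$, on which $F$ acts through $\Phi$. This identification preserves the colour of all but $o(|X|)$ points.

The graphs $G$ and $G(X')$ have the same vertices, with the same action of $\Phi$. So the fibre over $u$ has $|X^F|$ fixed points, and by (c) the number of points of $U$ fixed by $F$ is $(1-\delta)|X^F|+o(|X|)$. By \eqref{cheap},
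\[
\bigl||Y^F|-(1-\delta)|X^F|\bigr|=O(c\delta|X|).
\]
There are finitely many conjugacy classes of subgroups $F$. So if $c/\theta$ is small enough, then the left-hand side is at most $\theta\delta|X|$ for all of them.
\end{proof}

\section{Conclusions}\label{secConc}

\begin{proof}[Proof of Theorem~\ref{main}]
Decompose the group as in Theorem~\ref{struct}. All vertex groups are finitely presented and residually finite. Those that are finite or virtually $\Z^2$ are flexibly stable and shrinkable by Lemma~\ref{amen}. The virtual surface groups are flexibly stable by Theorem~\ref{flex} and shrinkable by Theorem~\ref{shrink}. So Lemma~\ref{gogstable} applies.
\end{proof}

Corollary~\ref{surf} follows, as each group mentioned there is virtually free or contains the fundamental group of a closed orientable surface with finite index.

MacManus \cite{Mac} proved that a finitely generated group quasi-isometric to a planar graph is virtually planar; see \cite{Mac2} for an extension to graphs excluding a minor. So the hypothesis of Theorem~\ref{main} can be put in purely geometric terms.

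\begin{cor}
Every finitely generated group that is quasi-isometric to a planar graph is stable.
\end{cor}

There is also an algorithmic reading, in the framework of Becker, Lubotzky and Mosheiff \cite{BLM}. It applies to all the presentations enumerated in \cite{GH}.

\begin{cor}
Let $\langle\SF\mid\RF\rangle$ be a finite presentation with a planar Cayley graph, and let $\eta>0$. There is a randomised test that inspects a bounded number of edges of an $\SF$-graph $X$ and has the following properties. It always accepts if $X$ satisfies the relators. It rejects with probability at least $0.99$ if $X$ is at distance more than $\eta|X|$ from every action on $|X|$ points.
\end{cor}
\begin{proof}
Let $\varepsilon$ be given by Theorem~\ref{main}, and check all relators at $\lceil5|\RF|/\varepsilon\rceil$ independent random points. In the second case $\df X>\varepsilon|X|$, so each point reveals a violation with probability more than $\varepsilon/|\RF|$.
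\end{proof}

\section{Further remarks}\label{secFR}

Theorem~\ref{main} does not survive the step from the plane to 3-space that is suggested in \cite{GH}. The standard Cayley complex of $F_2\times\Z$ is the product of a tree and a line, so it embeds in $\R^3$. But Ioana \cite{Ioa} proved that this group is not even flexibly stable.

\begin{problem}
Which groups with a Cayley complex embeddable in $\R^3$ are stable? In particular, is the fundamental group of a closed hyperbolic 3-manifold stable?
\end{problem}

For a virtual surface group, our proof with $c$ fixed and $\delta$ of order $\varepsilon\log(1/\varepsilon)$ corrects a defect of $\varepsilon|X|$ by $O(\varepsilon\log^3(1/\varepsilon)|X|)$ changes, without changing the number of points. However, this requires $|X|$ to be very large in terms of $\varepsilon$, so that there are enough twins. We do not know whether that restriction is needed.

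\begin{problem}
Are surface groups stable with $\eta=O(\varepsilon\log^C(1/\varepsilon))$ for some constant $C$, uniformly in the number of points?
\end{problem}

\end{document}
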